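\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\eps{\varepsilon}
\def\e{\mathrm{e}}
\def\dif{\mathrm{d}}
\def\tr{\operatorname{tr}}
\def\div{\operatorname{div}}
\def\<{\langle}\def\>{\rangle}
\def\mE{\mathbb E}\def\mP{\mathbb P}\def\mR{\mathbb R}\def\mL{\mathbb L}\def\mZ{\mathbb Z}
\def\cR{\mathcal R}\def\cE{\mathcal E}\def\cM{\mathcal M}\def\cS{\mathcal S}
\def\sF{\mathscr F}\def\sL{\mathscr L}
\allowdisplaybreaks

\begin{document}

\title[SDEs with jumps and measurable drifts]{Stochastic differential equations with jumps and measurable drifts: a sharp condition on the L\'evy measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
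We determine which L\'evy noises make SDEs with merely measurable drift strongly well posed. In dimension $d\geq2$, for non-degenerate noises of lower index greater than one, the theorems of Veretennikov (bounded drift), Krylov and R\"ockner (integrable drift) and Davie (path-by-path uniqueness) hold if and only if the noise has a Gaussian part or its L\'evy measure satisfies $\int_{|z|\leq1}|z|^2\log(1/|z|)\nu(\dif z)=\infty$. In particular, they hold for a class of pure jump noises. When the condition fails, there is a continuous, compactly supported, divergence-free drift for which the solution is unique in law but not strong.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a filtered probability space $(\Omega,\sF,(\sF_t)_{t\geq0},\mP)$ with the usual conditions, let $L$ be an $\sF_t$-L\'evy process in $\mR^d$ with generator
$$
\sL f=a\cdot\nabla f+\tfrac12\tr(Q\nabla^2f)+\int_{\mR^d}\big[f(\cdot+z)-f-1_{|z|\leq1}z\cdot\nabla f\big]\nu(\dif z).
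$$
Here $a\in\mR^d$, $Q$ is a nonnegative definite matrix and $\nu$ is a L\'evy measure. For a Borel function $b:\mR_+\times\mR^d\to\mR^d$ we study the stochastic differential equation (SDE)
\begin{equation}\label{sde}
\dif X_t=b_t(X_t)\dif t+\dif L_t,\qquad X_0=x.
\end{equation}
A \emph{solution} is an adapted c\`adl\`ag process such that, almost surely, $\int_0^t|b_s(X_s)|\dif s<\infty$ for all $t$ and \eqref{sde} holds in integral form. It is \emph{strong} if it is adapted to the completed filtration of $L$.

When $L$ is a Brownian motion, no smoothness of the drift is needed. Zvonkin \cite{Zv} in dimension one and Veretennikov \cite{Ve} in general proved strong well-posedness for bounded Borel $b$. Krylov and R\"ockner \cite{KR} proved it for $b\in L^q(\mR_+;L^p(\mR^d))$ with $\frac dp+\frac2q<1$. Davie \cite{Da} showed that for bounded $b$ the integral equation has only one solution for almost every path of the noise. See \cite{RZ,LZ} for critical drifts and \cite{HL} for path-by-path uniqueness with multiplicative noise. In the other direction, Hess-Childs and Rowan \cite{HR} recently showed that pathwise uniqueness can fail in the plane for drifts of any negative H\"older regularity.

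For pure jump noise the picture has been different. In dimension one, bounded Borel drifts are allowed for symmetric $\alpha$-stable noise with $\alpha>1$, see \cite{TTW,ABM}. In higher dimensions, all results known to us require some smoothness of $b$. Priola \cite{Pr1,Pr2} obtained pathwise and path-by-path uniqueness for stable noise when $b$ is H\"older continuous of order greater than $1-\alpha/2$. Wider classes of noises are treated in \cite{CSZ,CZZ}, and fractional Sobolev drifts in \cite{Zh}. Both situations appear in the work of Xie and Zhang \cite{XZ}, which is our starting point. With a non-degenerate Gaussian part they need only integrability of $b$, whereas for stable noise they need more than $1-\alpha/2$ derivatives. Extending the counterexample of \cite{HR} to stable noise is listed there as an open problem.

This leads to the question of which L\'evy noises can replace Brownian motion in the three classical theorems. We show that the dividing line is not the presence of a Gaussian part. Under a natural non-degeneracy assumption and for $d\geq2$, a pure jump noise can replace Brownian motion exactly when
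\begin{equation}\label{test}
\int_{|z|\leq1}|z|^2\log\frac1{|z|}\,\nu(\dif z)=\infty,
\end{equation}
see Theorem \ref{main4}. To our knowledge, this gives the first pure jump noises in dimension $d\geq2$ that regularize every bounded Borel drift.

Let us explain heuristically where \eqref{test} comes from. Put
\begin{equation}\label{Mm}
M(r):=Q+\int_{|z|\leq r}zz^*\nu(\dif z),\qquad m(r):=\text{the least eigenvalue of }M(r).
\end{equation}
For Brownian noise of variance $m$ and a drift bounded by one, scaling shows that nearby solutions separate at an exponential rate of order at most $1/m$. For two solutions at distance $r$, the jumps smaller than $r$ act like Brownian noise of variance $m(r)$, while the larger jumps move both solutions together. Doubling the distance should therefore take time $m(r)$, and leaving distance zero should take time $\int_0^1m(r)\dif r/r$. For isotropic pure jump noise, this is a multiple of the integral in \eqref{test}.

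We make this precise in three ways.
\begin{itemize}
\item For integrable drifts we use Zvonkin's transformation and Krylov's estimate, as in \cite{XZ}. The usual second derivative estimate is not available. We replace it by an estimate on frequency bands, with constant exactly $1/m$ and summable over the bands, and conclude by an Osgood argument.
\item For path-by-path uniqueness we couple the small jumps with a Brownian motion, separately at each scale, and use the Brownian theory there.
\item For the converse we use random shear flows which achieve the separation rate $1/m$ at every scale. The use of random drifts together with the Berry--Esseen theorem is taken from \cite{HR}.
\end{itemize}

Two examples illustrate the results.

\begin{example}\rm
Let $d\geq2$, $Q=0$, $\delta>0$ and
$$
\nu(\dif z)=1_{|z|\leq1}\,|z|^{-d-2}\big(\log(\e/|z|)\big)^{-1-\delta}\dif z .
$$
Then $m(r)\asymp(\log(\e/r))^{-\delta}$. If $\delta\leq1$, SDE \eqref{sde} is strongly well posed for all $b\in L^q(\mR_+;L^p(\mR^d))$ with $p,q<\infty$ and $\frac dp+\frac2q<1$, and path-by-path uniqueness holds for all bounded Borel $b$. If $\delta>1$, there is a continuous compactly supported $b$ with no strong solution. The same holds when the coordinates of $L$ are independent copies of the corresponding one-dimensional process.
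\end{example}

\begin{example}\rm
No $\alpha$-stable process with $\alpha<2$ satisfies \eqref{test}. So for $d\geq2$ the smoothness of the drift assumed in the pure jump theorems of \cite{Pr1,Zh,XZ} cannot be replaced by continuity.
\end{example}

The results are stated in Section 2. Section 3 contains estimates for Kolmogorov's equation, and Section 4 the Krylov estimates. Integrable drifts are treated in Section 5, path-by-path uniqueness in Section 6, and the counterexample in Section 7. The letters $c,C$ stand for positive constants that may vary from line to line, and $A\lesssim B$ means $A\leq CB$.

\section{Statement of main results}

\subsection{Strong well-posedness of SDEs with measurable drifts}
We write $\mL^q_p(T):=L^q([0,T];L^p(\mR^d))$. With $m$ as in \eqref{Mm}, we use two assumptions on the noise.
\begin{enumerate}
\item[{\bf (H$^\alpha$)}] For some $\alpha\in(1,2]$ and $c_0>0$, we have $m(r)\geq c_0r^{2-\alpha}$ for all $r\in(0,1]$.
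\item[{\bf (H$^{\log}$)}] $\displaystyle\int_0^1 m(r)\,\frac{\dif r}{r}=\infty$.
\end{enumerate}
The first says that the noise is at least as strong as a stable noise of index greater than one. No symmetry, density, scaling or moment condition is imposed on $\nu$.

\begin{theorem}[Integrable drift]\label{main1}
Assume {\bf (H$^\alpha$)} and {\bf (H$^{\log}$)}. Let $p,q\in(2,\infty)$ satisfy
\begin{equation}\label{pq}
\tfrac dp+\tfrac\alpha q<\alpha-1,
\end{equation}
and let $b\in\mL^q_p(T)$ for all $T>0$. Then for every $x\in\mR^d$, SDE \eqref{sde} has a strong solution, and pathwise uniqueness holds.
\end{theorem}

\begin{remark}\rm
If $\log m(r)/\log r$ converges as $r\to0$, for instance if $m$ is regularly varying, then {\bf (H$^{\log}$)} forces the limit to be zero. In this case {\bf (H$^\alpha$)} holds for every $\alpha<2$, and Theorem \ref{main1} covers the whole range $\frac dp+\frac2q<1$, $p,q\in(2,\infty)$.
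\end{remark}

\begin{theorem}[Path-by-path uniqueness]\label{main2}
Assume {\bf (H$^\alpha$)} and {\bf (H$^{\log}$)}, and let $b$ be bounded and Borel. Almost surely, for all $(s,x)\in\mR_+\times\mR^d$ simultaneously, the equation
$$
X_t=x+\int_s^tb_u(X_u)\dif u+L_t-L_s,\qquad t\geq s,
$$
has exactly one solution, and it depends continuously on $x$. For $s=0$ it is a strong solution of \eqref{sde}.
\end{theorem}

\subsection{Non-uniqueness and characterization of the noise}

\begin{theorem}[Non-uniqueness]\label{main3}
Let $d\geq2$ and $Q=0$, and suppose that the integral in \eqref{test} is finite. Then there is a continuous compactly supported drift $b$ on $\mR_+\times\mR^d$, smooth for $t>0$ and divergence-free, with the following property. On some filtered probability space, SDE \eqref{sde} has two solutions with the same noise and $X_0=Y_0=0$ such that, almost surely, $X_t\neq Y_t$ for all $t>0$.

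If {\bf (H$^\alpha$)} also holds, then for this drift and $x=0$ the solution is unique in law and there is no strong solution.
\end{theorem}

Call the noise \emph{non-degenerate} if $m(r)\geq c\tr M(r)$ for some $c>0$ and all $r\in(0,1]$. This holds for rotationally invariant processes and for processes with independent identically distributed coordinates.

\begin{theorem}[Characterization]\label{main4}
Let $d\geq2$, let $L$ be non-degenerate and satisfy {\bf (H$^\alpha$)}, and fix $p,q\in(2,\infty)$ satisfying \eqref{pq}. The following are equivalent.
\begin{enumerate}[(i)]
\item $Q\neq0$, or \eqref{test} holds.
\item For all $b\in\cap_{T>0}\mL^q_p(T)$ and all $x$, SDE \eqref{sde} has a pathwise unique strong solution.
\item The conclusions of Theorem \ref{main2} hold for all bounded Borel $b$.
\item For all continuous compactly supported $b$, SDE \eqref{sde} with $x=0$ has a strong solution.
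\end{enumerate}
\end{theorem}

\begin{proof}
By Fubini's theorem, (i) is equivalent to $\int_0^1\tr M(r)\dif r/r=\infty$. By non-degeneracy this is {\bf (H$^{\log}$)}. So (i) implies (ii) and (iii) by Theorems \ref{main1} and \ref{main2}. Each of these implies (iv), and (iv) implies (i) by Theorem \ref{main3}.
\end{proof}

\begin{remark}\rm
The drift in Theorem \ref{main3} depends on time. We do not determine the exact condition for time-independent drifts or for strongly anisotropic noises, and we do not treat multiplicative noise. In dimension one, \eqref{test} is not necessary for stable noise and time-independent bounded drifts, by \cite{TTW}.
\end{remark}

\section{A study of Kolmogorov's equation}

Assumption {\bf (H$^\alpha$)} is in force in Sections 3--6. Let $P_tf(x):=\mE f(x+L_t)$. Let $(\Delta_j)_{j\geq0}$ be the Littlewood--Paley blocks in the space variable, and $S_J:=\sum_{j\leq J}\Delta_j$. For $j\geq1$ the symbol $\varphi_j=\varphi(2^{-j}\cdot)$ of $\Delta_j$ is supported in $\{2^{j-1}\leq|\xi|\leq2^{j+1}\}$.

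For $r\in(0,1]$ we write $L=L^r+\bar L^r$, where $L^r$ consists of the Gaussian part and the compensated jumps of size at most $r$. The two processes are independent, and $L^r_t$ is centered with covariance $tM(r)$.

Estimates of the following type were used for stable-like noises in \cite{CZZ}. We need a version without any upper scaling bound.

\begin{lemma}\label{block}
For all $j\geq0$, $t\in[0,1]$ and $p\in[1,\infty]$,
$$
\|\Delta_jP_tf\|_p\leq C\e^{-ct2^{\alpha j}}\|f\|_p.
$$
\end{lemma}

\begin{proof}
The case $j=0$ is trivial. For $j\geq1$ put $r:=2^{-j-1}$ and $\lambda:=t4^jm(r)\gtrsim t2^{\alpha j}$. We may assume $\lambda\geq1$. Since the semigroup of $\bar L^r$ is a contraction, we may also replace $L$ by $L^r$.

Let $A:=(tM(r))^{1/2}$, and let $\e^{-\Psi}$ be the characteristic function of $A^{-1}L^r_t$. This variable is centered, has identity covariance, and its L\'evy measure is carried by the unit ball. Hence $|\nabla\Psi(\eta)|\lesssim|\eta|$, and all higher derivatives of $\Psi$ are bounded by constants depending only on their order and on $d$.

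On the support of $\eta\mapsto\varphi_j(A^{-1}\eta)$ we have $|A^{-1}\eta\cdot z|\leq1$ for $|z|\leq r$. Therefore
$$
\operatorname{Re}\Psi(\eta)\geq|\eta|^2/3,\qquad|\eta|^2\geq\lambda/4
$$
there. The derivatives of $\varphi_j(A^{-1}\cdot)$ are uniformly bounded, because $2^{-j}\|A^{-1}\|=\lambda^{-1/2}\leq1$ for the operator norm. Thus the $H^d$-norm of $\varphi_j(A^{-1}\cdot)\e^{-\Psi}$ is at most $C\e^{-c\lambda}$. This bounds the $L^1$-norm of its inverse Fourier transform, which is unchanged by linear changes of variables.
\end{proof}

Fix $p,q$ as in Theorem \ref{main1} and $T\in(0,1]$. Set
$$
\gamma:=\alpha-1-\tfrac dp-\tfrac\alpha q\in(0,1),\qquad\|f\|:=\|f\|_{\mL^q_p(T)},\qquad\|g\|':=\|g\|_{\mL^{q/2}_{p/2}(T)}.
$$
Note that $\|f^2\|'=\|f\|^2$. The function
$$
(\cR f)_t:=\int_t^TP_{s-t}f_s\,\dif s
$$
solves $(\partial_t+\sL)\cR f=-f$ with $(\cR f)_T=0$.

\begin{lemma}
With constants independent of $T\in(0,1]$,
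\begin{gather}
\|\Delta_j\cR f\|_\infty\lesssim2^{-(1+\gamma)j}\|f\|,\qquad\|\cR f\|_\infty+\|\nabla\cR f\|_\infty\lesssim T^{\gamma/\alpha}\|f\|,\label{R1}\\
\|\cR g\|_\infty\lesssim\|g\|',\qquad\|\nabla\cR g\|\lesssim T^{\gamma/\alpha}\|g\|'.\label{R2}
\end{gather}
In particular, $\sup_t\|(\cR f)_t\|_{C^{1+\gamma}}\lesssim\|f\|$.
\end{lemma}

\begin{proof}
By Lemma \ref{block} and Bernstein's inequality, for $p_1<p_2$ and $k=0,1$,
$$
\|\nabla^k\Delta_jP_tf\|_{p_2}\lesssim2^{j\sigma}\e^{-ct2^{\alpha j}}\|f\|_{p_1},\qquad\sigma:=k+\tfrac d{p_1}-\tfrac d{p_2}.
$$
Summing over $j$ gives $\|\nabla^kP_tf\|_{p_2}\lesssim t^{-\sigma/\alpha}\|f\|_{p_1}$. The first three estimates follow from H\"older's inequality in time; for the third we use $\frac dp+\frac\alpha q<\frac\alpha2$. The last one follows from Young's inequality, since the norm of $t^{-(1+d/p)/\alpha}$ in $L^{q/(q-1)}(0,T)$ is $CT^{\gamma/\alpha}$.
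\end{proof}

Let $\cS$ be the space of functions with $\|\nabla^kf\|<\infty$ for all $k\geq0$. For $f\in\cS$, all space derivatives of $\cR f$ are bounded, and It\^o's formula applies to it. For a scalar or vector-valued function $v$ we put
$$
\Gamma(v):=\sL|v|^2-2v\cdot\sL v=\tr(\nabla v\,Q\,\nabla v^*)+\int_{\mR^d}|v(\cdot+z)-v|^2\nu(\dif z).
$$
The last expression makes sense for $v\in C_b^1$, and $\Gamma(v)\lesssim\|v\|_{C^1}^2$.

\section{Krylov's estimate for semimartingales}

Consider a process of the form
\begin{equation}\label{Y}
Y_t=Y_0+L_t+\int_0^t\beta_s\dif s,\qquad\cE:=\mE\int_0^T|\beta_s|^2\dif s<\infty,
\end{equation}
where $Y_0$ is $\sF_0$-measurable and $\beta$ is progressively measurable. Write
$$
\<g\>_Y:=\mE\int_0^Tg_t(Y_t)\dif t.
$$
For $g\in\cS$, It\^o's formula gives
\begin{equation}\label{ito0}
\<g\>_Y=\mE(\cR g)_0(Y_0)+\mE\int_0^T\beta_t\cdot\nabla(\cR g)_t(Y_t)\dif t.
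\end{equation}
Since $p,q<\infty$, a bound for an occupation measure by $\|g\|$ or $\|g\|'$ extends from nonnegative $g\in C_c^\infty$ to nonnegative Borel $g$. We use this without further comment.

\begin{lemma}\label{kry}
For every Borel $g\geq0$, we have $\<g\>_Y\lesssim(1+\cE)\|g\|'$.
\end{lemma}

\begin{proof}
First add to $Y_0$ an independent Gaussian variable with covariance $\eps I$. Then the best constant $K$ in $\<g\>_Y\leq K\|g\|'$ is finite. For $0\leq g\in C_c^\infty$, \eqref{ito0} and \eqref{R2} give
$$
\<g\>_Y\lesssim\|g\|'+\cE^{1/2}K^{1/2}\|\nabla\cR g\|\lesssim(1+\cE^{1/2}K^{1/2})\|g\|'.
$$
Hence $K\lesssim1+\cE$. Now let $\eps\to0$.
\end{proof}

From now on, ``$T$ is small'' means that $T^{\gamma/\alpha}\|b\|$ is below a sufficiently small constant. Solutions are allowed to have any $\sF_0$-measurable initial value, so that our estimates can be applied on consecutive time intervals.

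\begin{lemma}\label{energy}
If $T$ is small, every solution $X$ of \eqref{sde} satisfies $\<g\>_X\lesssim\|g\|'$ for Borel $g\geq0$. In particular, $\<|b|^2\>_X\lesssim\|b\|^2$.
\end{lemma}

\begin{proof}
Let $\tau_n:=T\wedge\inf\{t:\int_0^t|b_s(X_s)|\dif s\geq n\}$. By It\^o's formula and \eqref{R1}, for $g\geq0$,
$$
\mE\int_0^{\tau_n}g_t(X_t)\dif t\lesssim\|g\|\Big(1+T^{\gamma/\alpha}\mE\int_0^{\tau_n}|b_t(X_t)|\dif t\Big).
$$
Take $g=|b|$, absorb the last term, and let $n\to\infty$. We get $\<|b|\>_X\lesssim\|b\|$, and then $\<g\>_X\lesssim\|g\|$ for all $g\geq0$.

Consequently, by density and It\^o's formula, for $0\leq g\in\mL^q_p(T)$,
$$
\<g\>_X\leq\|\cR g\|_\infty+\<|b|\,|\nabla\cR g|\>_X.
$$
By \eqref{R1} and \eqref{R2}, the map $g\mapsto|b|\,|\nabla\cR g|$ reduces both norms $\|\cdot\|$ and $\|\cdot\|'$ by a factor of at least $2$. Iterating $k$ times gives $\<g\>_X\lesssim\|g\|'+2^{-k}\|g\|$. Let $k\to\infty$, and remove the condition $\|g\|<\infty$ by monotone convergence.
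\end{proof}

Let $T$ be small, $f\in\mL^q_p(T)$ and $u:=\cR f$. Approximating $f$ by smooth functions and using \eqref{R1} and Lemma \ref{energy}, we obtain for every solution $X$,
\begin{equation}\label{ito}
u_t(X_t)=u_0(X_0)+\int_0^t(b\cdot\nabla u-f)_s(X_s)\dif s+\cM^X_t.
\end{equation}
Here $\cM^X$ is the square integrable martingale
$$
\cM^X_t=\int_0^t\nabla u_s(X_s)\dif L^c_s+\int_0^t\!\!\int_{\mR^d}\big[u_s(X_{s-}+z)-u_s(X_{s-})\big]\tilde N(\dif s,\dif z),
$$
where $L^c$ is the Gaussian part of $L$ and $\tilde N$ is its compensated jump measure. Moreover, by \eqref{R1} and the contraction principle, for every $g\in\mL^q_p(T)$ the equation
\begin{equation}\label{fix}
f=g+b\cdot\nabla\cR f
\end{equation}
has a unique solution, and $\|f\|\leq2\|g\|$.

\begin{lemma}\label{weak}
If $b\in\cap_{T>0}\mL^q_p(T)$, then \eqref{sde} has a solution on some filtered probability space, and the law of $(X,L)$ is unique. Assumption {\bf (H$^{\log}$)} is not needed for this.
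\end{lemma}

\begin{proof}
Let $X^n$ solve the equation with smooth compactly supported drifts $b^n$ that converge to $b$ in every $\mL^q_p(T)$. By Lemma \ref{energy}, on each finite interval the laws of $(X^n-L,L)$ are tight and
$$
\<|b^n-b^k|^2\>_{X^n}\lesssim\|b^n-b^k\|^2.
$$
Any limit $(X-L,L)$ inherits the Krylov estimate, and in the limit $L$ is a L\'evy process for the joint filtration. Passing to the limit first with $b^k$ in place of $b^n$, and then letting $k\to\infty$, shows that $X$ is a solution.

For uniqueness, let $T$ be small, $g\in C_c^\infty$, and let $f$ solve \eqref{fix}. By \eqref{ito},
$$
\mE\Big[\int_s^Tg_t(X_t)\dif t\,\Big|\,\sF_s\Big]=(\cR f)_s(X_s).
$$
The function $\cR f$ does not depend on the solution. By right continuity and induction, this determines the finite-dimensional distributions of $X$. Finally, $L$ is a function of $X$.
\end{proof}

\section{Strong well-posedness of SDEs with integrable drifts}

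\subsection{An estimate on frequency bands}
The next lemma replaces the second derivative estimate of the Brownian theory. It is essential that the loss is exactly one power of $m$, and that the main term on the right is $\<f^2\>_Y$, which can be summed over frequencies.

\begin{lemma}\label{key}
Let $Y$ be as in \eqref{Y} with $\cE\leq c_1$. Let $N\geq2$ and $0<\mu\leq1\wedge m(N^{-2/\gamma})$. For $f\in\cS$ put $[f]:=\|f\|+N^{-1}\|\nabla f\|$. If $[f]\leq1$, then $v:=\nabla\cR f$ satisfies
$$
\mu\<\Gamma(v)\>_Y\lesssim\<f^2\>_Y+\delta_f+N^{-2},\qquad\delta_f:=\|v\|_\infty+N^{-1}\|\nabla v\|_\infty,
$$
with a constant independent of $N$, $\mu$ and $f$.
\end{lemma}

\begin{proof}
We drop the subscript $Y$. By \eqref{R1}, $\delta_f\lesssim1$ and $\|\nabla v_t\|_{C^\gamma}\lesssim N$. Hence $|v(x+z)-v(x)-\nabla v(x)z|\lesssim N|z|^{1+\gamma}$. Square this and integrate over $|z|\leq N^{-2/\gamma}$ against $\nu$. By the definition of $m$ we get, pointwise,
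\begin{equation}\label{pt}
\mu|\nabla v|^2\lesssim\Gamma(v)+N^{-2}.
\end{equation}
Define
$$
H:=\sup\big\{\<|\nabla^2\cR f|^2\>^{1/2}:f\in\cS,\ [f]\leq1\big\}.
$$
This is finite, since $\|\nabla^2\cR f\|_\infty\lesssim N$.

We have $(\partial_t+\sL)v=-\nabla f$ and $v_T=0$. So It\^o's formula for $|v|^2$ gives
$$
\<\Gamma(v)\>\leq2\<v\cdot\nabla f\>+2\cE^{1/2}\|v\|_\infty\<|\nabla v|^2\>^{1/2}.
$$
Write $v\cdot\nabla f=\div G-f\div v$ with $G:=fv$. The components of $G$ belong to $\cS$, and $[G]\lesssim\delta_f$. Applying \eqref{ito0} to $\div G$ gives
$$
|\<\div G\>|\lesssim\|\nabla\cR G\|_\infty+\<|\nabla^2\cR G|^2\>^{1/2}\lesssim\delta_f(1+H).
$$
Therefore
\begin{equation}\label{close}
\<\Gamma(v)\>\lesssim\delta_f(1+H)+\<f^2\>^{1/2}\<|\nabla v|^2\>^{1/2}.
\end{equation}
By Lemma \ref{kry}, $\<f^2\>\lesssim1$. Combining \eqref{pt} and \eqref{close} and taking the supremum over $f$ gives $\mu H^2\lesssim1+H$, that is, $H\lesssim1/\mu$. Inserting this and \eqref{pt} into \eqref{close}, we obtain
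$$
\<\Gamma(v)\>\lesssim\delta_f/\mu+\big(\<f^2\>/\mu\big)^{1/2}\big(\<\Gamma(v)\>+N^{-2}\big)^{1/2}.
$$
Young's inequality finishes the proof.
\end{proof}

Since $m$ is nondecreasing, {\bf (H$^{\log}$)} implies
\begin{equation}\label{cond}
\sum_{i\geq0}4^i\,m(2^{-K4^i})=\infty\qquad\text{for every }K>0.
\end{equation}

\begin{lemma}\label{seq}
Under {\bf (H$^{\log}$)} there are positive integers $J_n$ and numbers $\mu_n\in(0,1]$, $n\geq1$, such that
$$
J_{n+1}\geq4J_n,\quad\mu_{n+1}\leq\mu_n/2,\quad\mu_n\leq m(2^{-2J_n/\gamma}),\quad\sum_n\mu_nJ_n=\infty.
$$
\end{lemma}

\begin{proof}
The sequence $a_i:=2^{-i}\wedge m(2^{-2\cdot4^i/\gamma})$ decreases to zero, and $\sum4^ia_i=\infty$ by \eqref{cond}. For each nonempty set $I_k:=\{i:2^{-k-1}<a_i\leq2^{-k}\}$, take $\mu:=2^{-k-1}$ and $J:=4^{\max I_k}$. Then $\sum_{i\in I_k}4^ia_i\leq3\mu J$. List these pairs in order of increasing $k$.
\end{proof}

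\subsection{Proof of Theorem \ref{main1}}
By Lemma \ref{weak} and the Yamada--Watanabe theorem \cite{Ku}, it suffices to prove pathwise uniqueness, and it is enough to do so for small $T$. Let $X,Y$ be solutions with $X_0=Y_0$, and put $Z:=Y-X$. Constants may now depend on $\|b\|$.

(i) \emph{Zvonkin's transformation.} Let $f$ solve \eqref{fix} with $g=b$, componentwise, and let $u:=\cR f$. For small $T$ the Lipschitz constant of $u_t$ is at most $1/4$. By \eqref{ito},
$$
\tilde Z_t:=Z_t+u_t(Y_t)-u_t(X_t)=\cM^Y_t-\cM^X_t
$$
is a martingale. The trace of its predictable bracket is $\int_0^tD_s\dif s$, where
$$
D_t:=\Gamma\big(u_t(\cdot+Z_t)-u_t\big)(X_t).
$$
The process $Z$ is continuous, and
\begin{equation}\label{comp}
\tfrac34|Z_t|\leq|\tilde Z_{t-}|\leq\tfrac54|Z_t|,\qquad|\tilde Z_t-\tilde Z_{t-}|\leq\tfrac12|Z_t|.
\end{equation}
The second bound holds for every possible value of the jump of $L$.

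(ii) \emph{Summation over the bands.} Take $J_n,\mu_n$ from Lemma \ref{seq} and put $J_0:=-1$. Define
$$
f^n:=\sum_{J_{n-1}<j\leq J_n}\Delta_jf,\qquad v^n:=\nabla\cR f^n,\qquad\ell:=\sum_{n\geq1}\mu_n\Gamma(v^n).
$$
With $N=2^{J_n}$, Bernstein's inequality gives $[f^n]\lesssim1$, and \eqref{R1} gives $\delta_{f^n}\lesssim2^{-\gamma J_{n-1}}$. By the Littlewood--Paley inequality (Mikhlin's theorem with random signs), $\|\sum_n|f^n|^2\|'\lesssim\|f\|^2$.

As in \cite{FF}, we use that for $s\in[0,1]$ the process $X+sZ$ is of the form \eqref{Y}. By Lemma \ref{energy} it has $\cE\lesssim1$. Lemmas \ref{key} and \ref{kry} therefore give
\begin{equation}\label{ell}
\sup_{s\in[0,1]}\<\ell\>_{X+sZ}\lesssim1.
\end{equation}

We have $\nabla S_{J_n}u=\sum_{k\leq n}v^k$ and $\sum_{k\leq n}\mu_k^{-1}\leq2\mu_n^{-1}$. So the Cauchy--Schwarz inequality gives $\mu_n\Gamma(\nabla S_{J_n}u)\leq2\ell$. Also $\|u_t-S_{J_n}u_t\|_{C^1}\lesssim\rho_n^2$, where $\rho_n:=2^{-\gamma J_n/2}$. Writing the increment of $S_{J_n}u$ as an integral of its gradient, we conclude that for every $n$,
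\begin{equation}\label{D}
\mu_nD_t\lesssim|Z_t|^2\int_0^1\ell_t(X_t+sZ_t)\dif s+\mu_n\rho_n^4.
\end{equation}

(iii) \emph{The Osgood argument.} Let $\chi:\mR\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
$$
G_n(w):=\log(1/\rho_n)\,\chi\big(\log|w|/\log\rho_n\big),\qquad G_n(0):=0.
$$
Then $G_n$ is smooth, $G_n(w)=\log(1/\rho_n)$ for $|w|\geq\rho_n$, and
$$
|\nabla^2G_n(w)|\lesssim|w|^{-2}1_{\rho_n^2\leq|w|\leq\rho_n}.
$$
By \eqref{comp}, every point of the segment from $\tilde Z_{t-}$ to $\tilde Z_t$ has norm between $|Z_t|/4$ and $2|Z_t|$. Hence It\^o's formula and Taylor's formula give
$$
\mE G_n(\tilde Z_t)\lesssim\mE\int_0^T1_{\rho_n^2/2\leq|Z_s|\leq4\rho_n}\,\frac{D_s}{|Z_s|^2}\,\dif s.
$$
Since $\rho_{n+1}\leq\rho_n^4$, the intervals $[\rho_n^2/2,4\rho_n]$ have bounded overlap. Multiply by $\mu_n$, sum over $n$, and use \eqref{D} and \eqref{ell}. This gives
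$$
\mE\sum_n\mu_nG_n(\tilde Z_t)\lesssim1+\sum_n\mu_n<\infty.
$$
But $\sum_n\mu_nG_n(w)=\infty$ for every $w\neq0$, because $\sum\mu_nJ_n=\infty$. Thus $\tilde Z_t=0$ almost surely for each $t$, and so $X=Y$ on $[0,T]$. \qed

\section{Path-by-path uniqueness}

It suffices to prove Theorem \ref{main2} on the time interval $[0,1]$. Put $b^J:=S_Jb$, and choose $\Lambda$ with $|b|,|b^J|\leq\Lambda$ for all $J$. Note that $|\nabla b^J|\lesssim2^J$. With $\theta:=X-L$, the equation becomes
\begin{equation}\label{ode}
\theta_t=\theta_s+\int_s^tb_u(\theta_u+L_u)\dif u.
\end{equation}
Fix an integer $R$. Let $\Theta$ be the compact set of $\Lambda$-Lipschitz paths on $[0,1]$ with $|\theta_0|\leq R$. A solution on a subinterval is extended by constants. It is enough to treat solutions in $\Theta$ for each $R$, and constants may depend on $R$ and $\Lambda$.

\subsection{Averaging along the noise}
The following lemma is in the spirit of \cite{Da,CG}. The treatment of null sets follows \cite{Da}.

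\begin{lemma}\label{avg}
Let $0<\kappa<(\alpha-1)/2$. There is an almost surely finite random variable $K$ such that for all $J\geq0$, $\theta\in\Theta$ and $0\leq s<t\leq1$,
\begin{equation}\label{av}
\Big|\int_s^t(b-b^J)_u(\theta_u+L_u)\dif u\Big|\leq K2^{-\kappa J}(2^{-J}+t-s).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\kappa'\in(\kappa,(\alpha-1)/2)$. We first show that for Borel $f$ with $|f|\leq1$,
\begin{equation}\label{av1}
\mE\sup_{\theta\in\Theta,\ s<t}\frac{|\int_s^t\Delta_jf_u(\theta_u+L_u)\dif u|}{2^{-j}+t-s}\lesssim2^{-\kappa'j}.
\end{equation}
Let $g$ be $\Delta_jf$ or a component of $2^{-j}\nabla\Delta_jf$, and put $A^g_{s,t}(x):=\int_s^tg_u(x+L_u)\dif u$ for $0\leq t-s\leq2^{-j}$.

By Lemma \ref{block}, the martingale $u\mapsto\mE[A^g_{s,t}(x)|\sF_u]$, $u\in[s,t]$, differs from $A^g_{s,u}(x)$ by $O(2^{-\alpha j})$. So its initial value and its increments over time steps of length $2^{-\alpha j}$ are $O(2^{-\alpha j})$. There are $O(2^{(\alpha-1)j})$ such steps. By Burkholder's inequality, for every $k<\infty$,
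$$
\|A^g_{s,t}(x)\|_{L^k(\Omega)}\leq C_k2^{-(\alpha+1)j/2}.
$$
The map $(s,t,x)\mapsto A^g_{s,t}(x)$ is Lipschitz with constant $O(1)$. Using a net of mesh $4^{-j}$, which has $O(4^{(d+2)j})$ points, and taking $k$ large, we get
$$
\mE\sup_{t-s\leq2^{-j},\ |x|\leq R+\Lambda}|A^g_{s,t}(x)|\lesssim2^{-(1+\kappa')j}.
$$
For $g=\Delta_jf$, Fubini's theorem gives
$$
\int_s^tg_u(\theta_u+L_u)\dif u=A^g_{s,t}(\theta_s)+\int_s^t\dot\theta_u\cdot A^{\nabla g}_{u,t}(\theta_u)\dif u.
$$
This proves \eqref{av1} for $t-s\leq2^{-j}$. Longer intervals are handled by subdivision.

Next let $U\subset[0,1]\times\mR^d$ be open, and let $0\leq f\leq1_U$ be continuous. Then $f=S_Jf+\sum_{j>J}\Delta_jf$ pointwise, with bounded partial sums, and $\int_0^1\|S_Jf_u\|_\infty\dif u\lesssim2^{Jd}|U|$. Letting $f\uparrow1_U$ and using \eqref{av1}, we obtain for every $J$,
$$
\mE\sup_{\theta\in\Theta}\int_0^11_U(u,\theta_u+L_u)\dif u\lesssim2^{Jd}|U|+2^{-\kappa'J}.
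$$
The set where $b^J$ does not converge to $b$ is Lebesgue null, so it is contained in open sets of arbitrarily small measure. Hence, almost surely, for every $\theta\in\Theta$ we have $b^J_u(\theta_u+L_u)\to b_u(\theta_u+L_u)$ for almost every $u$. Now \eqref{av} follows by dominated convergence and by summing \eqref{av1} over $j>J$.
\end{proof}

\subsection{Comparison with Brownian motion}
Gaussian approximation of small jumps is classical, see \cite{AR}. A crude rate is enough for us.

\begin{lemma}\label{coup}
On an extension of the probability space there is a Brownian motion $B$ with covariance $M(r)$, independent of $\bar L^r$, such that
$$
\mE\sup_{t\leq1}|L^r_t-B_t|\lesssim r^{1/15}.
$$
\end{lemma}

\begin{proof}
The generators of $L^r$ and $B$ commute, and on a smooth function $\phi$ they differ by at most $Cr\|\nabla^3\phi\|_\infty$. So $|\mE\phi(L^r_h)-\mE\phi(B_h)|\lesssim r\|\nabla^3\phi\|_\infty$ for $h\leq1$. Mollifying a Lipschitz function at scale $r^{1/3}$ shows that the $1$-Wasserstein distance between these two laws is $O(r^{1/3})$.

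Couple the increments over $n$ intervals of length $h=1/n$ optimally and independently, and complete $B$ by Brownian bridges. We have $\mE\sup_{t\leq h}|L^r_t|^4\lesssim h^2+hr^2$, and the same bound holds for $B$. Thus the expected uniform error is at most $C(nr^{1/3}+(n^{-1}+r^2)^{1/4})$. Take $n:=\lceil r^{-4/15}\rceil$.
\end{proof}

We use the following result of Mohammed, Nilsen and Proske \cite{MNP}. Let $W$ be a standard Brownian motion, and let $h$ be smooth and compactly supported with $|h|\leq\Lambda$. Then for every $k\geq2$ the solutions of $\dif X=h_t(X)\dif t+\dif W$ satisfy
\begin{equation}\label{mnp}
\mE|X_t(x)-X_t(y)|^k\leq C_k|x-y|^k,\qquad t\leq1,
\end{equation}
where $C_k\geq2$ depends only on $k,d,\Lambda$. By approximation, this remains true if $h$ is bounded by $\Lambda$, measurable in $t$ and uniformly Lipschitz in $x$.

Fix $\kappa$ as in Lemma \ref{avg}. Choose $k$ so large that $\vartheta:=1-(d+1)/k$ satisfies
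\begin{equation}\label{k}
1+\tfrac4k-\vartheta(1+\kappa)\leq-\tfrac\kappa2,\qquad\tfrac4k-\vartheta\kappa\leq-\tfrac\kappa2.
\end{equation}
Put $h_J:=J\,m(2^{-45J})/\log_2C_k$.

\begin{lemma}\label{step}
Almost surely, the following holds for all sufficiently large $J$. If $\theta,\tilde\theta\in\Theta$ solve \eqref{ode} on $[s,t]\subset[0,1]$ and $t-s\leq h_J$, then
$$
|\theta_s-\tilde\theta_s|\leq2^{-\kappa J}\quad\Longrightarrow\quad|\theta_t-\tilde\theta_t|\leq2^{-\kappa J/4}.
$$
\end{lemma}

\begin{proof}
Let $r:=2^{-45J}$ and $m:=m(r)$. Take $B$ from Lemma \ref{coup} and put $\hat L:=B+\bar L^r$. Outside an event of probability $O(2^{-J})$,
\begin{equation}\label{g1}
\sup_{t\leq1}|L_t-\hat L_t|\leq4^{-J}.
\end{equation}
Since $M(r)\geq mI$, after a further extension we may write $\hat L=\sqrt m\,W+V$, where $W$ is a standard Brownian motion independent of $V$.

Let $\phi_{s,t}$ be the flow of $\dot\theta=b^J_t(\theta+\hat L_t)$. Given $V$, the process $\theta+\sqrt m\,W$ solves an SDE with noise $\sqrt m\,W$ and a drift bounded by $\Lambda$. The scaling $X_t\mapsto X_{mt}/m$ makes the noise standard and preserves the bound on the drift. Applying \eqref{mnp} on consecutive intervals of length $m$, we get for $t-s\leq h_J$,
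$$
\mE|\phi_{s,t}(x)-\phi_{s,t}(y)|^k\leq C_k^{1+(t-s)/m}|x-y|^k\leq C_k2^J|x-y|^k.
$$
By Kolmogorov's criterion, the $\vartheta$-H\"older seminorm of $\phi_{s,t}$ on the ball of radius $R+2\Lambda$ has $k$-th moment $O(2^J)$. Hence, outside an event of probability $O(2^{-J})$,
\begin{equation}\label{g2}
|\phi_{s,t}(x)-\phi_{s,t}(y)|\leq2^{4J/k}|x-y|^\vartheta
\end{equation}
for all $x,y$ in that ball and all $s,t\in2^{-J}\mZ\cap[0,1]$ with $0\leq t-s\leq h_J$.

Carry out these constructions for all $J$ on one product extension. By the Borel--Cantelli lemma, \eqref{g1} and \eqref{g2} hold for all large $J$, almost surely. The assertion of the lemma concerns only the path of $L$. So by Fubini's theorem it suffices to derive it from \eqref{av}, \eqref{g1} and \eqref{g2}. In the rest of the proof, constants may depend on $K$.

Let $t_i:=i2^{-J}$. The Lipschitz constant of $b^J$ is $O(2^J)$. So \eqref{av}, \eqref{g1} and Gronwall's inequality give, for a solution $\theta$,
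$$
|\theta_{t_{i+1}}-\phi_{t_i,t_{i+1}}(\theta_{t_i})|\lesssim2^{-(1+\kappa)J}.
$$
Suppose first that $s,t$ are grid points. As in \cite{Sh}, we telescope $\phi_{t_i,t}(\theta_{t_i})$ over $s\leq t_i\leq t$. By \eqref{g2} and \eqref{k},
$$
|\theta_t-\phi_{s,t}(\theta_s)|\lesssim2^J\,2^{4J/k}\,2^{-\vartheta(1+\kappa)J}\leq2^{-\kappa J/2}.
$$
The same holds for $\tilde\theta$. If $|\theta_s-\tilde\theta_s|\lesssim2^{-\kappa J}$, then \eqref{g2} and \eqref{k} give $|\theta_t-\tilde\theta_t|\lesssim2^{-\kappa J/2}$.

For general $s,t$, move both inwards to the grid, which changes each path by $O(2^{-J})$. If $[s,t]$ contains no grid point, the Lipschitz bound alone suffices. For large $J$, the constant is absorbed by passing from $\kappa/2$ to $\kappa/4$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
Work on the event where Lemmas \ref{avg} and \ref{step} hold. Let $\theta,\tilde\theta$ be solutions on $[s,t]$ with $\theta_s=\tilde\theta_s$, and let $n_0$ be large. By \eqref{cond} there is $n_1$ with $\sum_{n_0<n\leq n_1}h_{4^n}\geq1$. Divide $[s,t]$ into consecutive, possibly trivial, intervals of lengths at most $h_{4^{n_1}},\dots,h_{4^{n_0+1}}$, in this order. Applying Lemma \ref{step} on each of them gives
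$$
|\theta_t-\tilde\theta_t|\leq2^{-\kappa4^{n_0}}.
$$
Since $n_0$ is arbitrary, uniqueness follows.

By \eqref{av}, the map $\theta\mapsto\int_s^tb_u(\theta_u+L_u)\dif u$ is continuous on $\Theta$. Together with \eqref{av} again, this shows that every limit point of the solutions with drift $b^J$ solves \eqref{ode}. By compactness a solution exists. By uniqueness the whole sequence converges, so the solution is adapted to the filtration of $L$. Compactness and uniqueness also give continuity in the initial value. \qed

\section{Non-uniqueness of SDEs with jumps}

In this section $d\geq2$, $Q=0$ and the integral in \eqref{test} is finite. We identify $\mR^2$ with the plane of the first two coordinates, and write $\omega^\perp$ for the rotation of $\omega\in\mR^2$ by $\pi/2$.

\subsection{A random drift}
For $k\geq0$ put
$$
r_k:=2^{-k},\qquad\sigma_k:=r_k+\int_{\mR^d}(|z|^2\wedge r_k^2)\nu(\dif z).
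$$
Our assumption gives $\sum\sigma_k<\infty$. Choose $a_k\in(0,1]$ with $a_k\to0$ and $\sum\sigma_k/a_k^2<\infty$. Let $A\geq1$ be a constant to be fixed below, and set
$$
\tau_k:=\frac{r_k^2}{10\sigma_k},\qquad\eps_k:=\frac{a_k\tau_k}{r_k}\leq\frac1{10},\qquad n_k:=\Big\lceil\frac{A^2}{\eps_k^2}\Big\rceil.
$$
Then $n_k\tau_k\leq20A^2\sigma_k/a_k^2$. So the times $t_k:=\sum_{j>k}n_j\tau_j$ are finite and decrease to zero. For $k\geq1$ we call $[t_k,t_{k-1}]$ \emph{stage $k$}, and divide it into $n_k$ intervals of length $\tau_k$.

Write $L_t$ as $tc_k$, plus the compensated jumps of size at most $r_k$, plus the larger jumps. A larger jump occurs before time $\tau_k$ with probability at most $1/10$. By Doob's inequality, the compensated part exceeds $r_k/2$ before that time with probability at most $4/10$. Thus
\begin{equation}\label{stay}
\mP\Big(\sup_{t\leq\tau_k}|L_t-tc_k|\leq r_k/2\Big)\geq\tfrac12.
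\end{equation}

Let $\omega_k$ be uniform on the unit circle of $\mR^2$, and $\varphi_{k,i}$ uniform on $[0,2\pi)$, all independent of each other and of $L$. Fix $\eta\in C_c^\infty(0,1)$ with $0\leq\eta\leq1$ and $\int\eta=1/2$. On the $i$-th interval $[s,s+\tau_k]$ of stage $k$, define
$$
b_t(x):=a_k\,\eta\Big(\frac{t-s}{\tau_k}\Big)\cos\Big(\frac{\omega_k\cdot(x-(t-s)c_k)}{r_k}+\varphi_{k,i}\Big)\,\omega_k^\perp.
$$
Put $b_t:=0$ for $t=0$ and $t\geq t_0$. Every realization of $b$ is bounded and continuous, smooth for $t>0$, and divergence-free.

Let $X^n,Y^n$ solve \eqref{sde} from time $t_n$ on, with
$$
X^n_t=L_t,\qquad Y^n_t=L_t+(r_n,0,\dots,0)\qquad\text{for }t\leq t_n.
$$
Set $w_k:=(Y^n_{t_k}-X^n_{t_k})/r_k\in\mR^2$ for $k\leq n$.

\begin{lemma}\label{amp}
If $A$ is large enough, then $\sup_n\mE|w_0|^{-1/2}<\infty$, where the expectation is over both $L$ and $b$.
\end{lemma}

\begin{proof}
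Fix a stage $k\leq n$ and condition on the noise and the drift up to time $t_k$. Write $w:=w_k$, $\omega:=\omega_k$ and $y:=\omega\cdot w$. During the stage the drift is orthogonal to $\omega$. So $\omega\cdot(Y^n-X^n)$ is constant, and $\omega\cdot X^n$ has the same increments as $\omega\cdot L$. The increment of $(Y^n-X^n)/r_k$ over the $i$-th interval $[s,s+\tau_k]$ is therefore
$$
\eps_k\operatorname{Re}\Big[(\e^{\mathrm iy}-1)\,\e^{\mathrm i(\omega\cdot X^n_s/r_k+\varphi_{k,i})}I_i\Big]\omega^\perp,
$$
where
$$
I_i:=\int_0^1\eta(u)\exp\big(\mathrm i\,\omega\cdot(L_{s+u\tau_k}-L_s-u\tau_kc_k)/r_k\big)\dif u.
$$
Given $\omega$, the $I_i$ are independent and identically distributed. They satisfy $|I_i|\leq1/2$, and $|I_i|\geq1/4$ with probability at least $1/2$ by \eqref{stay}. The quantities $\omega\cdot X^n_s$ do not depend on the phases of the present stage. Hence
$$
2w_{k-1}=w+2|\sin(y/2)|\,S\,\omega^\perp,\qquad S:=\eps_k\sum_{i=1}^{n_k}|I_i|\cos\varphi_i',
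$$
where the $\varphi'_i$ are independent, uniform, and independent of $(\omega,L)$.

Given $\omega$, the summands of $S$ are independent, centered and bounded by $1$, and their total variance is at least $n_k\eps_k^2/64\geq A^2/64$. By the Berry--Esseen theorem,
$$
\sup_{x\in\mR}\mP\big(|S-x|\leq\sqrt A\,\big|\,\omega\big)\leq CA^{-1/2},
$$
where $C$ is an absolute constant, as are all constants in the rest of this proof.

We always have $|w_{k-1}|\geq|y|/2$. Moreover $\mE|y|^{-1/2}=C|w|^{-1/2}$, since $\omega$ is uniform. If $|w|>1$, this gives $\mE|w_{k-1}|^{-1/2}\leq C$.

If $|w|\leq1$, then $2|\sin(y/2)|\geq|y|/2$. So for some $x$ depending only on $w$ and $\omega$,
$$
|w_{k-1}|\geq\tfrac12|y|\max\big(1,\tfrac12|S-x|\big).
$$
It follows that $\mE|w_{k-1}|^{-1/2}\leq CA^{-1/4}|w|^{-1/2}$.

Fix $A$ so that $CA^{-1/4}\leq1/2$. Removing the conditioning, we obtain
$$
\mE|w_{k-1}|^{-1/2}\leq\tfrac12\mE|w_k|^{-1/2}+C.
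$$
Since $|w_n|=1$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{main3}}
By Lemma \ref{amp} and Fatou's lemma, there are a realization of $b$ and a subsequence along which
$$
\sup_n\mE|Y^n_{t_0}-X^n_{t_0}|^{-1/2}<\infty,
$$
where the expectation is now over $L$ only. Fix this $b$.

The paths $X^n-L$ and $Y^n-L$ are $1$-Lipschitz. So along a further subsequence, $(X^n-L,Y^n-L,L)$ converges in law to some $(X-L,Y-L,L)$. The increments of $L$ after any time $t$ are independent of the triple up to time $t$, and this passes to the limit. Since $b$ is bounded and continuous, $X$ and $Y$ both solve \eqref{sde} with initial value $0$.

By lower semicontinuity, $\mE|Y_{t_0}-X_{t_0}|^{-1/2}<\infty$. Hence $X_{t_0}\neq Y_{t_0}$ almost surely. On every interval $[\delta,\infty)$ with $\delta>0$, the drift is Lipschitz in $x$, so the equation is uniquely solvable forwards and backwards. Therefore $X_t\neq Y_t$ for all $t>0$.

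To obtain compact support, write $b=\nabla^\perp\Psi$ in the first two coordinates. Here $\Psi$ is given by the formula for $b$ with $\cos(\cdot)\,\omega_k^\perp$ replaced by $r_k\sin(\cdot)$. Replace $b$ by $\nabla^\perp(\chi\Psi)$, where $\chi\in C_c^\infty(\mR^d)$ equals $1$ on the unit ball. The new drift has all the stated properties. Keep $X$ and $Y$ until one of them leaves the unit ball, which takes a positive time, and continue both with the new drift. They remain distinct at all positive times.

Finally, assume {\bf (H$^\alpha$)}. The drift belongs to every $\mL^q_p(T)$, so by Lemma \ref{weak} the law of $(X,L)$ is unique. If some solution were of the form $F(L)$, then every solution would equal $F(L)$ almost surely. This contradicts $X\neq Y$. \qed

\end{document}
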